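\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{parag}[theorem]{}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\kk}[1]{\bk^{[#1]}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}

\title[Birational endomorphisms of the affine plane]{The structure of birational endomorphisms\\ of the affine plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

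\begin{abstract}
Let $\bk$ be a field. We prove that every birational endomorphism of $\aff^2_\bk$ can be reached from the identity, without ever leaving the polynomial maps, by composing on the right with automorphisms and with maps of two explicit kinds: automorphisms of the complement of a line, and mutations along the polynomials $x^a(x^ly+p(x))^b$. This gives a recursive construction of all birational endomorphisms. Mutations with arbitrarily large exponents are needed. For algebraically closed $\bk$, we also factor an endomorphism with $q$ missing curves into $q$ morphisms of Gizatullin surfaces, each with one missing curve.
\end{abstract}

\maketitle

\section{Introduction}

The ground field $\bk$ is arbitrary, except in Section~\ref{S:Giz}, where it is algebraically closed. We write $B=\kk2$ when $B$ is a polynomial algebra in two variables over $\bk$. As in \cite{CD1}, $A\preceq B$ means that $A\subseteq B$ are two such algebras with the same field of fractions. Curves are integral.

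\begin{definition}
A \emph{birational endomorphism} of $\aff^2$ is a polynomial map $\Phi=(P,Q)$ such that $\bk(P,Q)=\bk(x,y)$. It is the morphism $\Spec B\to\Spec A$ attached to $A=\bk[P,Q]\preceq B=\bk[x,y]$. A curve of $\Spec A$ is \emph{missing} if its generic point is not in the image. We write $q(B)$ for the number of missing curves and $\delta(B)$ for the sum of their degrees in the coordinates $P,Q$.
\end{definition}

The components of birational endomorphisms are the good field generators, and the very good and very bad field generators of \cite{CD1} are defined in terms of $\preceq$. The problem of describing all pairs $A\preceq B$ goes back to Abhyankar's seminar in the early 1970s; see \cite{CD3}. It was asked there whether the automorphisms and the map $(x,xy)$ generate the monoid of birational endomorphisms, and Russell showed that they do not \cite[4.7]{Dai1}. Daigle \cite{Dai1,Dai2} developed the general theory and found many more irreducible elements. A family is described explicitly in \cite{CR}, and \cite{SY} decides membership in the submonoid generated by the automorphisms and $(x,xy)$. Cassou-Nogu\`es and Daigle \cite{CD2} classified certain endomorphisms whose missing curves are lines, proved that every generating set has unbounded degree, and judged a list of all irreducible elements to be ``probably hopeless''. To our knowledge, no description of arbitrary birational endomorphisms has been given.

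We obtain one by allowing factors that are not polynomial, while requiring all partial products to be polynomial. Each factor removes one curve from the plane and puts in another.

\begin{definition}\label{exch}
Let $B=\kk2$, and let $(x,y)$ be any pair such that $B=\bk[x,y]$.
\begin{enumerate}
\item[(i)] A \emph{line exchange} replaces $B$ by $B'=\bk[x',y']$, where
$$
x'=x^{\pm1},\qquad y'=x^ry+p(x),\qquad r\in\ZZ,\ \ p\in\bk[x,x^{-1}].
$$
\item[(ii)] A \emph{chart of $B$ of level $l\ge0$} is a pair $(x,z)$ with $z=x^ly+p(x)$, where $p\in\bk[x]$, $\deg p<l$, and $p(0)\ne0$ if $l>0$. (So $z=y$ if $l=0$.) Given a chart, take coprime integers $a\ge1$, $b\ge0$, put $t=x^az^b$, and take $e\in\ZZ$ and an irreducible $\pi\in\bk[t]$ with $\pi(0)=1$. The \emph{mutation} with these data replaces $B$ by $B'=\bk[x',y']$, where
$$
x'=x\,\pi(t)^{eb},\qquad z'=z\,\pi(t)^{-ea},\qquad y'=\frac{z'-\tilde p(x')}{x'^{\,l}} .
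$$
Here $\tilde p$ is the unique polynomial of degree $<l$ such that $z'\equiv\tilde p(x')$ modulo $x^l$ after the substitution $z=p(x)$.
\end{enumerate}
An \emph{exchange} is a line exchange or a mutation. We use the same words for the birational maps $(x,y)\mapsto(x',y')$.
\end{definition}

Our main result is Theorem~\ref{main}: \emph{every birational endomorphism of $\aff^2$ can be written as
$$
\Phi=\alpha_0\circ\theta_1\circ\alpha_1\circ\cdots\circ\theta_\nu\circ\alpha_\nu ,
$$
where the $\alpha_i$ are automorphisms, the $\theta_i$ are exchanges, and every initial segment $\alpha_0\circ\theta_1\circ\cdots\circ\theta_i\circ\alpha_i$ is a polynomial map.} The number of mutations is at most the total degree of the missing curves. The last condition in italics is what distinguishes this statement from the Noether--Castelnuovo theorem. It turns the factorization into a construction of exactly the birational endomorphisms: start from the identity, and apply an exchange whenever the result is polynomial. This is a divisibility test along one curve, and \ref{ascent} tells in which coordinates it can succeed. We do not claim that the factorization is unique, and we do not list the irreducible elements of the monoid.

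Theorem~\ref{sharp} shows that mutations cannot be avoided, and that the exponent $b$ cannot be bounded. Theorem~\ref{giz} gives a factorization in which all factors are morphisms. It says that Abhyankar's question has a positive answer in a larger category: every birational endomorphism is a composite of morphisms with a single missing curve, if the intermediate surfaces are allowed to be Gizatullin surfaces \cite{Giz}. Affine ruled surfaces were already used to study birational endomorphisms in \cite{CR}.

The proofs rest on a divisibility property of pole orders (\ref{divis}) and on Newton polygons. Several ingredients have a history. Proposition~\ref{rect} is the analogue for pairs of Russell's theorem that field generators are rectangular \cite{Rus}. The polynomials $x^az^b$ appear in the classification of polynomials with general fibre $\mathbb{C}^*$ by Saito and Suzuki \cite{Sai,Suz}. Mutations of level $0$ are cluster transformations \cite{FZ}. They act on Newton polygons as in \cite{ACGK}, and their role in the group preserving $dx\wedge dy/xy$ is the subject of \cite{Bla}. Comparing the height of an edge with the height on the opposite side is also the test for minimality of Fano polygons in \cite{KNP}. For isomorphisms between complements of affine plane curves in general, see \cite{BFH}.

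\section{Special and ordinary points}

\begin{notation}
Until the end of Section~\ref{S:Giz} we fix $A=\bk[P,Q]=\kk2$ and put $K=\Frac A$ and $V=\bk+\bk P+\bk Q$. A \emph{plane over $A$} is a ring $B\succeq A$. Let $\PP$ be the projective plane containing $\Spec A$ by means of $(1:P:Q)$, and let $L$ be its line at infinity.

A \emph{model} is a regular projective surface over $\bk$ with function field $K$. A \emph{prime divisor} $E$ is a curve on some model, two curves being identified when they have the same local ring $\OO_E\subset K$. Its valuation is $v_E$. We use freely that rational maps from models are resolved by blowing up closed points, that birational morphisms of models are composites of such blowings-up, and that every prime divisor appears after finitely many blowings-up of its successive centers \cite[\S8.3, \S9.2]{Liu}. The \emph{base points} of a model $S$ are those of $S\dashrightarrow\PP$.

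Put $N(E)=\max\{-v_E(f)\mid 0\ne f\in V\}\ge0$, and call $E$ \emph{polar} if $N(E)>0$. If $\rho:S\to\PP$ is a model dominating $\PP$, then $\rho^*L=\sum N(E)E$, and the union of the polar curves of $S$ is connected. For a curve $E\subset S$ that is not polar, put $\deg E=\rho^*L\cdot E$. This is the degree of the divisor of poles of $(1,P,Q)$ on the normalization of $E$. It is the usual degree if $E$ is a curve of $\Spec A$, and is zero otherwise.

The missing curves of a plane $B$ over $A$ are the curves of $\Spec A$ that are not, as prime divisors, curves of $\Spec B$. Hence $\delta(B)=0$ only if $B=A$. When we pass from $B$ to another plane over $A$, $\delta$ increases by the degrees of the curves removed and decreases by the degrees of the curves put in.
\end{notation}

\begin{definition}\label{special}
For a prime divisor $E$, let $S_E$ be the model obtained from $\PP$ by blowing up the successive centers of $E$ until $E$ appears. Suppose that $E$ is polar and \emph{rational}, meaning that its residue field is purely transcendental over $\bk$. Then all these centers are $\bk$-rational points, and $E$ is a projective line in $S_E$. A closed point of this line is \emph{special} if it lies on another polar curve of $S_E$, and \emph{ordinary} otherwise.
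\end{definition}

We view the closed points of $E$ as places of its residue field, so these notions make sense on any model.

\begin{remark}\label{facts}
All points of $L$ are ordinary, and $N(L)=1$. Let $E\neq L$ be as in \ref{special}.
\begin{enumerate}
\item[(a)] The divisor $E$ has one or two special points, and they are $\bk$-rational. If $N(E)=1$ it has only one. Indeed, the last center blown up lies on one or two polar curves, and $N(E)$ is the sum of their multiplicities.
\item[(b)] If $f,g\in V$ have poles of order $N(E)$ along $E$, then the residue of $f/g$ is in $\bk$. Indeed, the center of $E$ on $\PP$ is a rational point.
\end{enumerate}
\end{remark}

\begin{lemma}\label{divis}
Let $E$ be a rational polar curve on a model $S$ dominating $\PP$. Let $\Gamma$ be a connected union of polar curves of $S$, other than $E$, which meets $E$ at an ordinary point $c$. Let $G$ be a component of $\Gamma$.
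\begin{enumerate}
\item[(a)] The center of $G$ on $S_E$ is $c$. Consequently $N(E)$ divides $N(G)$, and $S_G$ is obtained from $S_E$ by at least one blowing-up.
\item[(b)] If $G$ is rational, then a connected union of polar curves of $S$ that contains $E$ but not $G$ can meet $G$ only at special points.
\end{enumerate}
\end{lemma}

\begin{proof}
The model $S$ dominates $S_E$. The image of $\Gamma$ in $S_E$ is a point or a union of polar curves other than $E$, and it contains $c$. As $c$ lies on no such curve, the image is $\{c\}$. Near $c$ the pull-back of $L$ to $S_E$ is $N(E)E$, and (a) follows. If (b) failed, we could apply (a) with $E$ and $G$ interchanged, and each of $S_E$, $S_G$ would strictly dominate the other.
\end{proof}

\begin{lemma}\label{base}
Let $E$ be a regular rational polar curve on any model $S$. Let $c\in E$ be an ordinary point that lies on no other polar curve of $S$. If $c$ is a base point, then the exceptional curve $G$ of the blowing-up of $c$ is not polar. Equivalently, $\sigma^hV\subseteq\mm_c^h$, where $h=N(E)$ and $\sigma$ is a local equation of $E$.
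\end{lemma}

\begin{proof}
We have $\sigma^hV\subseteq\mm_c$, so $N(G)<h$. Suppose that $G$ is polar, and take a model that contains $G$ and dominates $S$ and $\PP$. On it, $G$ is joined to $E$ by a chain of polar curves. The first curve of the chain that is not contracted to $c$ is a polar curve of $S$ through $c$, so it is $E$. By \ref{divis}(a), $h$ divides $N(G)$, which is impossible.
\end{proof}

\section{Newton polygons; properties of exchanges}

\begin{parag}\label{torus}
A \emph{torus chart} is a pair $(x,z)$ such that $K=\bk(x,z)$ and $A\subseteq\bk[x^{\pm1},z^{\pm1}]$. Its \emph{polygon} $\Delta$ is the convex hull of the exponents $(i,j)$ of the monomials $x^iz^j$ occurring in $1,P,Q$. It is two-dimensional and contains the origin. Lengths of edges are lattice lengths.

For primitive $u\in\ZZ^2$, let $E_u$ be the toric divisor along which $x^iz^j$ has order $-\langle u,(i,j)\rangle$. Then $N(E_u)$ is the \emph{height} $h(u)=\max_\Delta\langle u,\cdot\rangle$, attained on a face $\Delta^u$. Choose a primitive $w$ orthogonal to $u$, let $t$ be the monomial with exponent $w$, and let $s$ be a monomial whose exponent has product $1$ with $u$. Every $f\in V$ has an expansion
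\begin{equation}\label{expand}
f=\sum_{i=-h(-u)}^{h(u)}f_i(t)\,s^i,\qquad f_i\in\bk[t^{\pm1}],
\end{equation}
and $E_u$ has residue field $\bk(t)$. If $h(u)=0$, then $\deg E_u$ is the length of $\Delta^u$.

Suppose that $h=h(u)>0$. The points $t=\infty$ and $t=0$ of $E_u$ correspond to the two \emph{ends} of $\Delta^u$, on the sides $w$ and $-w$ respectively. (We distinguish the two ends even if $\Delta^u$ is a vertex.) We call an end special or ordinary according to the type of this point. The other points of $E_u$ are given by irreducible $\pi\in\bk[t]$ with $\pi(0)=1$. Such a point is a \emph{root} of $\Delta^u$ if $\pi\mid f_h$ for all $f\in V$. An edge $\Delta^u$ is \emph{heavy} if $h(u)>h(-u)$.
\end{parag}

\begin{lemma}\label{roots}
Assume that $h=h(u)>0$.
\begin{enumerate}
\item[(a)] If $\pi$ is an ordinary root of $\Delta^u$, then $\pi^i\mid f_i$ for all $i>0$ and $f\in V$. In particular, $\Delta^u$ has length at least $h\deg\pi$.
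\item[(b)] If $\Delta^u$ is an edge and $E_u\ne L$, then the $f_h$ are proportional and $\Delta^u$ has a root.
\item[(c)] If $\Delta^u$ is an edge with no ordinary root, then one of its ends is ordinary.
\end{enumerate}
\end{lemma}

\begin{proof}
On a toric model containing $E_u$, a root $\pi$ is a base point with local parameters $s^{-1},\pi$. So (a) is \ref{base}. Part (b) follows from \ref{facts}(b). Part (c) is clear if $E_u=L$. Otherwise there is a special root by (b), hence at most one special end by \ref{facts}(a).
\end{proof}

\begin{lemma}\label{ends}
Assume that $h=h(u)>0$ and that the end $M$ of $\Delta^u$ on the side $w$ is ordinary. Let $\varepsilon$ be the edge of $\Delta$ that follows $M$ on that side.
\begin{enumerate}
\item[(a)] We have $M\in h\ZZ^2$. If $\varepsilon$ has positive height, then $M$ is special as an end of $\varepsilon$.
\item[(b)] If $\varepsilon$ has positive height and $h(-u)<h$, then $h(-u)=0$, and the other end of $\varepsilon$ is $chw$ for some integer $c\ge1$.
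\end{enumerate}
\end{lemma}

\begin{proof}
Walk along $\partial\Delta$ from $M$, starting with $\varepsilon$, for as long as the edges have positive height. We claim that every vertex $M_1$ that we reach, $M$ included, is in $h\ZZ^2$.

Note that $M_1\neq0$, so $h(u')=\langle u',M_1\rangle>0$ for $u'$ in the interior of the normal cone of $M_1$. Choose a basis $u_1,u_2$ of $\ZZ^2$ in that interior (on the side $w$ of $u$ if $M_1=M$). Take a smooth complete fan that refines the normal fan of $\Delta$ and has $u,u_1,u_2$ among its rays. The corresponding model has no base points at the torus-fixed points. So, after the base points are resolved, $E_{u_1}$ and $E_{u_2}$ lie in a chain of polar toric curves which meets $E_u$ at the ordinary point $t=\infty$. By \ref{divis}(a), $h$ divides $\langle u_1,M_1\rangle$ and $\langle u_2,M_1\rangle$. This proves the claim. Applying \ref{divis}(b) to such a chain completes the proof of (a).

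For (b), change the basis so that $u=(1,0)$, $M=(h,0)$ and $w=(0,-1)$. Then $\varepsilon$ belongs to the lower boundary of $\Delta$. Its other end $M_1$ is in $h\ZZ^2$ and has first coordinate strictly between $-h$ and $h$. Since $0\in\Delta$ and $0\notin\varepsilon$, we get $M_1=(0,-ch)$ with $c\ge1$. If $h(-u)>0$, the next edge is not vertical, so it has positive height. It ends at a point of $h\ZZ^2$ with negative first coordinate, contrary to $h(-u)<h$.
\end{proof}

\begin{proposition}\label{rect}
Let $B\neq A$ be a plane over $A$, and choose coordinates $(x,y)$ of $B$ that minimize $d=\max(\deg P,\deg Q)$. After a linear change of $(x,y)$, there are $m,n\ge1$ such that
$$
(m,n)\in\Delta\subseteq[0,m]\times[0,n].
$$
\end{proposition}

\begin{proof}
We have $d\ge2$, so the line at infinity of $(x,y)$ is not $L$. By \ref{facts}(b), the homogeneous parts of degree $d$ of the elements of $V$ are multiples of one form $H$. By \ref{base}, an ordinary zero of $H$ has multiplicity $d$. So in all cases $H$ has at most two zeros, they are rational, and we may assume that $H=x^my^n$.

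It suffices to show that no edge has an outer normal $u=(a,b)$ with $a,b\ge1$. Such an edge would have $u\ne(1,1)$, height $h\ge d\ge2$, and length at most $h/ab<h$. By \ref{roots} it has a special root and an ordinary end $M$. By \ref{ends}(a), $M/h$ is a point of $\mathbb{N}^2$ whose product with $u$ is $1$. By symmetry we may assume that $M=(h,0)$, $a=1$ and $b\ge2$. Then $d=h$. The special root is $y/x^b=\lambda$ with $\lambda\in\bk^*$. In the coordinates $(x,y-\lambda x^b)$, the polygon still satisfies $i+bj\le h$ but no longer contains $(h,0)$. So $d$ decreases, a contradiction.
\end{proof}

We turn to exchanges. The inverse of a line exchange is a line exchange, and a line exchange preserves $\bk[x^{\pm1},y]$. The next lemma gives the corresponding facts for mutations. If $(x,z)$ is a chart of $B$, then $x$ and $z$ are prime in $B$, and $B[1/xz]=\bk[x^{\pm1},z^{\pm1}]$.

\begin{lemma}\label{mut}
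In the situation of \ref{exch}(ii):
\begin{enumerate}
\item[(a)] $\tilde p$ exists and is unique, $(x',z')$ is a chart of $B'$ of level $l$, and $B$ is the mutation of $B'$ with data $a,b,\pi,-e$;
\item[(b)] $B[1/\pi]=B'[1/\pi]$, and $\pi$ is prime in $B$ and in $B'$;
\item[(c)] if $A\subseteq B$, then $A\subseteq B'$ if and only if $A\subseteq\bk[x'^{\pm1},z'^{\pm1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $t=x'^az'^b$, the ring $R=\bk[x,z,\pi^{-1}]$ equals $\bk[x',z',\pi^{-1}]$. If $l=0$, then $B[1/\pi]=R=B'[1/\pi]$. Let $l>0$ and $I=(x^l,z-p(x))R$. Since $a\ge1$ and $\pi(0)=1$, we have $R/I=\bk[x]/(x^l)$, and $1,x',\dots,x'^{\,l-1}$ is a basis of this ring. So there is a unique $\tilde p$ of degree $<l$ with $z'-\tilde p(x')\in I$, and $\tilde p(0)=p(0)$. The ideal $I'=(x'^{\,l},z'-\tilde p(x'))R$ is contained in $I$ and also has colength $l$. Hence $I'=I$, and
$$
B[1/\pi]=R[x^{-l}I]=R[x'^{-l}I']=B'[1/\pi].
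$$
The equality $I'=I$ also gives the last assertion of (a). The element $\pi$ is prime in $B[1/xz]$ and is not divisible in $B$ by $x$ or $z$, so it is prime in $B$. The same holds in $B'$. Finally, (c) follows from $B'=B'[1/\pi]\cap B'[1/x'z']$.
\end{proof}

\begin{lemma}\label{reduce}
Let $(x,z)$ be a chart of a plane $B$ over $A$. Suppose that $\Delta$ has a heavy edge with an ordinary root $\pi$, parallel to a primitive vector $(a,b)$ with $a\ge1$, $b\ge0$. Then some mutation $B'$ of $B$ is a plane over $A$ with $\delta(B')<\delta(B)$.
\end{lemma}

\begin{proof}
Let $\Delta^u$ be the edge, put $h=h(u)$, and use \eqref{expand} with $t=x^az^b$. By \ref{roots}(a), there is a largest $e_0\ge1$ such that $\pi^{e_0i}\mid f_i$ for all $i>0$ and $f\in V$. Mutate with $e=\pm e_0$, the sign being chosen so that the monomial in $x',z'$ with the same exponent as $s$ is $s'=\pi^{e_0}s$. Then $f=\sum f_i\pi^{-e_0i}s'^{\,i}$, so $A\subseteq B'$ by \ref{mut}(c).

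The divisor $E_u$ is the same for both charts, and $\pi$ is an ordinary point of it. By \ref{roots}(a) and the maximality of $e_0$, it is not a root for the new chart. Thus, on the curve $\pi=0$ of $B'$, some $f\in V$ has a pole of order $h$ at $s'=\infty$, and this curve has degree at least $h\deg\pi$. On the curve $\pi=0$ of $B$, the elements of $V$ are polynomials in $s^{-1}$ of degree at most $h(-u)$ over $\bk[t]/(\pi)$. That curve therefore has degree at most $h(-u)\deg\pi$. All other curves of $B$ and $B'$ are the same, by \ref{mut}(b).
\end{proof}

Two planes over $A$ are \emph{linked} if one is obtained from the other by a sequence of line exchanges through planes over $A$.

\begin{lemma}\label{toric}
Let $(x,z)$ be a chart of a plane $B$ over $A$. Suppose that the origin is a vertex of $\Delta$, and let $\Delta^u$ be an edge through it. Then $B$ is linked to a plane whose curves are those of the torus $\Spec\bk[x^{\pm1},z^{\pm1}]$, the divisor $E_u$, and one more toric divisor.
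\end{lemma}

\begin{proof}
The normal cone of $\Delta$ at the origin is strictly convex and two-dimensional. It has $u$ as an extremal ray, and it contains $(0,-1)$ because $B\subseteq\bk[x^{\pm1},z]$. Subdivide it into unimodular cones, with $(0,-1)$ among the rays. For each of these cones, the monomials whose exponents are nonpositive on it span a plane over $A$. The curves of this plane are those of the torus and the two divisors of the cone. Adjacent cones give planes of the form $\bk[x_1,y_1]$ and $\bk[x_1^{-1},x_1^ry_1]$. A cone with the ray $(0,-1)$ gives $\bk[x,x^rz]$ or $\bk[x^{-1},x^rz]$, which is a line exchange of $B$.
\end{proof}

\section{The factorization theorem}

\begin{theorem}\label{main}
Let $\bk$ be any field and let $A\preceq B$. Then there is a sequence
$$
A=B_0,\ B_1,\ \dots,\ B_\nu=B
$$
such that $A\preceq B_i$ for all $i$, and each $B_i$ is obtained from $B_{i-1}$ by an exchange. At most $\delta(B)$ of these exchanges are mutations.
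\end{theorem}

Choosing coordinates on each $B_i$ gives the statement of the introduction. Since exchanges are reversible, the theorem follows by induction on $\delta$ from the next result.

\begin{proposition}\label{descent}
Among the planes linked to a given plane over $A$, consider those with the smallest $\delta$. Among these, consider those with the largest $q$. Choose one of them, $B$, and coordinates $(x,y)$ of $B$, so that $d=\max(\deg P,\deg Q)$ is as small as possible. If $B\ne A$, then some mutation $B'$ of $B$ is a plane over $A$ with $\delta(B')<\delta(B)$.
\end{proposition}

\begin{proof}
The choices are possible because $q\le\delta$. Assume that $B\neq A$ and that there is no such mutation. By \ref{reduce}:
\begin{equation}\label{noroot}
\begin{minipage}{.85\textwidth}
\emph{In no chart of $B$ does a heavy edge parallel to a vector $(a,b)$ with $a\ge1$, $b\ge0$ have an ordinary root.}
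\end{minipage}
\end{equation}
We shall derive a contradiction. Arrange the conclusion of \ref{rect}; it is unaffected by translating or interchanging $x$ and $y$.

\medskip\noindent
\emph{Step 1. After a translation, $(m,n)$ is the only point of $\Delta$ with $i=m$, and the only one with $j=n$.}

Let $F=E_{(0,1)}$ and $F'=E_{(1,0)}$ be the curves $y=\infty$ and $x=\infty$ of $\PP^1\times\PP^1$. Then $N(F)=n$ and $N(F')=m$. The curves meet at $(\infty,\infty)$, which is not a base point. For $f\in V$, let $g_f\in\bk[x]$ be the coefficient of $y^n$ in $f$. Every common zero of the $g_f$ is a special point of $F$. Indeed, we may translate $x$ so that this zero is not $x=0$. It is then a root of the top edge of $\Delta$, which is heavy, and \eqref{noroot} applies. The same holds for $F'$ and the coefficients of $x^m$.

We claim that the point $x=\infty$ of $F$ is special. Suppose that it is ordinary. By \ref{divis}, $n\mid m$ and the point $y=\infty$ of $F'$ is special.

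Suppose that $F=L$. Then $n=1$, the polynomials $g_P,g_Q$ have no common zero, and $g_P/g_Q$ generates $\bk(x)$. So $m=1$. By \ref{facts}, $y=\infty$ is the only special point of $F'$, and the coefficients of $x$ are multiples of one polynomial of degree $1$. The zero of this polynomial is ordinary, a contradiction.

So $F\ne L$, and the $g_f$ are multiples of one polynomial of degree $m$, whose zeros are special and hence rational. Translate $x$ so that this polynomial vanishes at $0$. The curve $x=0$ of $B$ then has degree less than $n$.

Consider the torus charts $(x,z)$ with $z=x^{m/n}y+p(x)$ and $p\in\bk[x]$. The polygon of such a chart lies in the strip $0\le j\le n$, and the right end of its top face is the ordinary end $(0,n)$. By \ref{ends}, either the polygon lies in $\{i\le0\}$, or the next edge joins $(0,n)$ to $(cn,0)$ for some integer $c\ge1$. In the second case this edge has a special end, so it has a root by \ref{roots}(b). As the edge has length $n$ and height $cn$, the root is rational, whether it is special or ordinary. Let it be $z/x^c=\lambda$. Replacing $z$ by $z-\lambda x^c$ preserves the inequality $i+cj\le cn$ and removes the vertex $(cn,0)$. After finitely many such replacements the polygon lies in $\{i\le0\}$, that is, $A\subseteq\bk[x^{-1},z]$. This plane is a line exchange of $B$. It trades the curve $x=0$, of degree less than $n$, for a curve of degree $n$. This contradicts the minimality of $\delta$ and proves the claim.

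It follows that $F\ne L$ and that $F$ has at most one special point other than $x=\infty$. So the $g_f$ are multiples of $(x-\lambda)^m$ for some $\lambda\in\bk$. The same argument applies to $F'$, and a translation completes Step~1.

\medskip
Interchange $x$ and $y$, if necessary, so that $n\le m$. We note that
\begin{equation}\label{nosac}
A\not\subseteq\bk[x,xy].
\end{equation}
Otherwise $\bk[x,xy]$ would be linked to $B$. Being contained in $B$, it would have no new missing curve, hence the same $\delta$ and $q$. But $P$ and $Q$ would have degree at most $m<d$ in $x,xy$.

\medskip\noindent
\emph{Step 2. Choice of a chart and of a heavy edge.}

Keep $x,y$ fixed. Consider the charts $(x,z)$, $z=x^ly+p(x)$, with the following property: $m-ln\ge1$, and $M=(m-ln,n)$ is the only point of the polygon with $i\ge m-ln$ and the only one with $j\ge n$. By Step~1 the chart of level $0$ has this property. Choose such a chart of maximal level $l$. From now on $\Delta$ is its polygon, which lies in $\{j\ge0\}$. The curves of $B$ are those of the torus, together with $X=\{x=0\}$ and $Z=\{z=0\}=E_{(0,-1)}$. The curve $X$ is toric only if $l=0$, and is then $E_{(-1,0)}$.

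The two edges at $M$ have directions $(\sigma_1,1)$ and $(\sigma_2,1)$ with $0<\sigma_1<\sigma_2$. Call them $\varepsilon_1$ (on the right) and $\varepsilon_2$ (on the left). We have:
\begin{equation}\label{left}
\text{$\varepsilon_2$ does not end at a point $(-\eta,0)$ with $\eta>0$.}
\end{equation}
Otherwise this would be the only point of $\Delta$ with $i\le-\eta$. Some $f\in V$ would then lie in $x^{-\eta}(\bk^*+x\bk[x,z])$, and would have a pole along $X$.

Put $h_+(\sigma)=\max_\Delta(i-\sigma j)$ and $h_-(\sigma)=\max_\Delta(\sigma j-i)$. As $j\ge0$ on $\Delta$, $h_+$ is nonincreasing and $h_-$ is nondecreasing. If neither $\varepsilon_1$ nor $\varepsilon_2$ is heavy, then
$$
h_+(\sigma_1)\le h_-(\sigma_1)\le h_-(\sigma_2)\le h_+(\sigma_2)\le h_+(\sigma_1),
$$
so these numbers have a common value $\eta$. A point where $h_-(\sigma_1)$ is attained must then have $j=0$ and lie on $\varepsilon_2$. So $(-\eta,0)\in\varepsilon_2$, and similarly $(\eta,0)\in\varepsilon_1$. As $\varepsilon_1\ne\varepsilon_2$, we get $\eta>0$, contrary to \eqref{left}.

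Thus we can choose a heavy edge $\varepsilon=\Delta^u\in\{\varepsilon_1,\varepsilon_2\}$. Let $M'$ be its other end, and let $w=(a,b)$ be the primitive vector pointing from $M'$ to $M$. Then $a,b\ge1$ and $u=\pm(b,-a)$. Put
$$
t=x^az^b,\qquad h=h(u),\qquad h^*=h(-u)<h .
$$
We have $v_X(t)=a$ and $v_Z(t)=b$. For any finite set of nonpolar prime divisors $G$ along which $t$ vanishes,
\begin{equation}\label{fibre}
\sum_G v_G(t)\deg G\le h+h^* .
\end{equation}
To see this, take a model $\rho:S\to\PP$ that contains the divisors $G$ and on which $t$ is a morphism. The left side is at most the intersection number of $\rho^*L$ with the fibre $t=0$. Computed on the generic fibre, this number is $h+h^*$, by \eqref{expand}.

\medskip\noindent
\emph{Step 3. The ends of $\varepsilon$.}

By \eqref{noroot} and \ref{roots}(c), at least one end of $\varepsilon$ is ordinary. If $M'$ is ordinary, then
\begin{equation}\label{dagger}
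M'\in h\ZZ^2\quad\text{and}\quad[0,M']\subseteq\partial\Delta .
\end{equation}
Indeed, the next edge cannot end at a point $-chw$ with $c\ge1$, since $j\ge0$ on $\Delta$. So by \ref{ends} it has height $0$, and it contains the origin.

If $M$ is ordinary as an end of $\varepsilon$, then
\begin{equation}\label{ddagger}
\begin{minipage}{.85\textwidth}
$h^*=0$, and $\Delta$ has an edge $[0,M'']$, where $M''\in h\ZZ^2$ has both coordinates positive.
\end{minipage}
\end{equation}
Indeed, if the other edge at $M$ has positive height, then \ref{ends}(b) gives $h^*=0$ and a vertex $M''=chw$, and $[0,M'']=\Delta^{-u}$. If that edge has height $0$, it is $[0,M]$ and we take $M''=M$. In this case $h_-(\sigma_2)=0$ (if $\varepsilon=\varepsilon_1$) or $h_+(\sigma_1)=0$ (if $\varepsilon=\varepsilon_2$), and $h^*=0$ by monotonicity.

\medskip\noindent
\emph{Step 4. Conclusion.} We distinguish three cases. Note that $M'/h$ is primitive when \eqref{dagger} holds, since its product with $u$ is $1$.

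\smallskip
\emph{Case 1: \eqref{dagger} holds and $M'$ is not on the axis $j=0$.} Then the origin is a vertex and $[0,M']$ is an edge. Its divisor $C$ has degree $h$. Since $M'/h$ and $w$ form a basis of $\ZZ^2$, and $w$ points from $M'$ into $\Delta$, we have $v_C(t)=1$. Clearly $C\ne Z$. If $C=X$, then $l=0$, $M'=(0,h)$ and $a=1$, so that $n=h+bm>m$, which is false. Thus $C$ is not a curve of $B$, and \eqref{fibre} gives $\deg X+\deg Z\le h^*<\deg C$. The plane containing $C$ provided by \ref{toric} has smaller $\delta$ than $B$, a contradiction.

\smallskip
\emph{Case 2: \eqref{dagger} holds and $M'$ is on the axis $j=0$.} Then $M'=(\pm h,0)$ and $b=1$. By \eqref{left}, $M'=(h,0)$, $\varepsilon=\varepsilon_1$ and $u=(1,-a)$. If the end $M$ were ordinary, \eqref{ddagger} would give $i\ge aj$ on $\Delta$. Then $A\subseteq\bk[x,x^az]\subseteq\bk[x,xy]$, contrary to \eqref{nosac}. So $M$ is special and $E_u\neq L$. All roots of $\varepsilon$ are special, so there is exactly one, say $t=\lambda\in\bk^*$. Taking $s=x$ in \eqref{expand}, we find that the $f_h$ are multiples of $(t-\lambda)^n$, while the $f_i$ with $i<h$ are polynomials of degree less than $n$. Now
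$$
t-\lambda=x^{l+a}y+(x^ap(x)-\lambda),\qquad h=m-(l+a)n .
$$
So $(x,t-\lambda)$ is a chart of level $l+a$ with the property required in Step~2. This contradicts the maximality of $l$.

\smallskip
\emph{Case 3: \eqref{dagger} fails.} Then \eqref{ddagger} holds, and the origin is a vertex. The divisor $C$ of the edge $[0,M'']$ is different from $X$ and $Z$, and $\deg C\ge h$. Let $B'$ be the plane provided by \ref{toric}, with toric curves $C$ and $C'$. Then
$$
0\le\delta(B')-\delta(B)=\deg X+\deg Z-\deg C-\deg C' ,
$$
whereas $\deg X+\deg Z\le h$ by \eqref{fibre}. Hence $\delta(B')=\delta(B)$, $\deg C'=0$ and $\deg X+\deg Z=h$. If $X$ and $Z$ both had positive degree, we would have $q(B')=q(B)+1$, contrary to the choice of $B$. So one of them has degree $h$.

If $\deg Z=h$, the face of $\Delta$ on the axis $j=0$ joins the origin to a point $(\pm h,0)$. The product of this point with $u$ is a nonzero multiple of $h$ in the interval $[0,h]$. So the point lies on $\varepsilon$. It is therefore $M'$, and \eqref{dagger} holds, a contradiction. If $\deg X=h$ and $l=0$, the same argument applies to the axis $i=0$.

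Finally, let $l\ge1$. We have $|bi-aj|\le h$ on $\Delta$, so $j\ge h$ implies $i\ge0$. Substitute $z=x^ly+p(x)$ in an element of $V$. For $r\ge h$, the coefficient of $y^r$ comes from monomials $x^iz^j$ with $j\ge h$, so it is divisible by $x$. Thus $\deg X<h$. This last contradiction proves \ref{descent}, and with it \ref{main}.
\end{proof}

To use \ref{main} as a construction, one needs to know which exchanges of a plane $B$ over $A$ are again planes over $A$. Those with $B\subseteq B'$ always are. The others occur only in a few coordinate systems, up to triangular automorphisms:

\begin{proposition}\label{ascent}
Let $B\neq A$ be a plane over $A$, with coordinates $(x_0,y_0)$ as in \ref{rect}. Suppose that an exchange in the coordinates $(x,y)$ gives a plane $B'$ over $A$ with $B\not\subseteq B'$. Then $x$, or $y+g(x)$ for some $g\in\bk[x]$, is a polynomial of degree $1$ in $x_0$ alone or in $y_0$ alone.
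\end{proposition}

\begin{proof}
Let $v$ be the valuation of the new curve of $B'$. It is nonnegative on $A$ but not on $B$. By \ref{rect}, $v(x_0)$ and $v(y_0)$ are not both negative; say $v(x_0)<0\le v(y_0)$. It is well known that a variable of $B$ which is not in $\bk[y_0]$ has constant leading coefficient as a polynomial in $x_0$. Such a variable has negative value. So it suffices to show that $v(x)\ge0$ or $v(y+g(x))\ge0$ for some $g$.

Suppose that $v(x)<0$. For a mutation, $v(x)=-eb$, so $v(z)=ea>0$, and $y=(z-p(x))/x^l$ has positive value. For a line exchange, let $g$ be the polynomial part of $x^{-r}p(x)$. Then $y+g(x)$ differs from $x^{-r}y'$ by an element of positive value. If $r\ge0$ we are done. If $r<0$, then $v$ is a monomial valuation in $x$ and $y+g(x)$ with negative weights, so $v(P)<0$, which is false.
\end{proof}

\section{Factorization through Gizatullin surfaces}\label{S:Giz}

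In this section $\bk$ is algebraically closed, of any characteristic. Let $W$ be a normal affine surface with function field $K$. A \emph{chain model} of $W$ is a model $S$, together with a simple normal crossings chain $D\subset S$ of smooth rational curves and a proper birational morphism $S\setminus D\to W$. We call $W$ a \emph{Gizatullin surface} if it has a chain model. The affine plane is one. The curves of $W$ are the curves of $S$ that meet $D$ and are not contained in it.

\begin{theorem}\label{giz}
Let $W$ be a Gizatullin surface, for instance $\aff^2$, and let $W\to\aff^2$ be a birational morphism with $q\geq1$ missing curves. Then it is a composite
$$
W=W_0\to W_1\to\cdots\to W_q=\aff^2
$$
of birational morphisms of Gizatullin surfaces, each with exactly one missing curve.
\end{theorem}

\begin{proof}
Write the target as $\Spec A$. Choose a chain model $(S,D)$ of $W$ with as few base points as possible, infinitely near ones included. The polar curves of $S$ form a subchain of $D$, and all base points lie on them. No base point is a node of $D$ or lies on a tip of $D$, since blowing it up would give a better chain model.

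We claim that, after blowing up points of $D$ if necessary, the boundary becomes $D_1\cup\Gamma$ with the following properties. The curve $D_1$ is a chain containing all the polar curves. The curve $\Gamma$ is nonempty and connected, has no polar component and no base point, and meets $D_1$ at a single point, which lies on a polar curve.

If some component of $D$ is not polar, take for $\Gamma$ a maximal nonpolar subchain. Assume from now on that all components are polar. Suppose that some $E\subseteq D$ has an ordinary base point $c$. By \ref{base}, the exceptional curve over $c$ is not polar. A base point on it can only be its intersection with $E$, and \ref{base} applies again there. Continuing in this way, we resolve the base points over $c$ by nonpolar curves, and take their union as $\Gamma$.

The remaining case is that all base points on $S$ are special. There is at least one, for otherwise $D$ would be the preimage of $L$ and $W=\Spec A$. Among the components of $D$ with a base point, choose $E$ so that $S_E$ has the largest Picard number. It is not a tip. By \ref{facts}(a), one of the two nodes on $E$ is an ordinary point $c$. Let $\Theta$ be the part of $D$ beyond $c$, and let $\tilde S\to S$ be the minimal resolution of the base points. By \ref{divis}(a) and the choice of $E$, there is no base point on $\Theta$. So $\tilde S\to S$ is an isomorphism near $\Theta$, and $\Theta$ meets no polar curve of $\tilde S$ outside $\Theta$ except $E$. The fibre of $\tilde S\to S_E$ over $c$ is a connected union of polar curves which contains $\Theta$ but not $E$. It therefore equals $\Theta$. Hence $\Theta\subset S$ can be contracted to a smooth point, without creating a base point and with $E$ remaining smooth. We get a chain model with the same number of base points, in which the tip $E$ has a base point. This contradiction proves the claim.

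Let $S'$ be the model with boundary $D_1\cup\Gamma$, and let $C$ be the component of $\Gamma$ that meets $D_1$. Then $\deg C>0$, so $C$ is a missing curve of $W\to\Spec A$.

The divisor $H=\sum N(E)E$ on $S'$ is supported in $D_1$. It is the direct image of the pull-back of $L$, so it is nef and $H^2>0$. Replace $H$ repeatedly by $nH+E$, with $n\gg0$ and $E\subseteq D_1$ a component such that $H\cdot E>0$. Since $D_1$ is connected, we reach an effective $H$ with support $D_1$ and with positive degree on every component of $D_1$. A line bundle that is ample on its base locus is semiample \cite{Fuj}. So a multiple of $H$ defines a birational morphism, and $S'\setminus D_1$ is proper over the normal affine surface $W_1=\Spec\OO(S'\setminus D_1)$.

Thus $W_1$ is a Gizatullin surface, and $A\subseteq\OO(W_1)\subseteq\OO(W)$. The only curve of $W_1$ that is not a curve of $W$ is $C$. So $W\to W_1$ has one missing curve and $W_1\to\Spec A$ has $q-1$. If $q=1$ then $W_1=\Spec A$; otherwise we conclude by induction.
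\end{proof}

\section{Mutations cannot be avoided}

The field $\bk$ is again arbitrary. The following family comes from the rank two cluster recurrence of Kronecker type \cite{FZ}.

\begin{example}\label{kron}
Fix $r\ge2$. Put $\xi=xy$ and $t=x^{r+1}y^r$, and define
$$
G_0=G_1=1,\qquad \xi\,G_{j+1}=(1+\xi+t)\,G_j-G_{j-1}.
$$
We claim that
$$
\Phi_r=(P,Q)=\big(xy^2G_{r+2}^2,\ yG_{r+1}^2\big)
$$
is a birational endomorphism.

The recurrence gives $G_{j+1}=G_j+\sum_{i=1}^j t\,\xi^{\,i-j-1}G_i$. By induction, for $j\ge2$, $G_j$ is a combination of $1$ and of the monomials $t^\alpha\xi^{-\beta}$ with $1\le\alpha\le\beta\le j-1$. Moreover $1$, $t\xi^{1-j}$ and $(t/\xi)^{j-1}$ have coefficient $1$. So $G_{r+1}$ and $yG_{r+2}$ are polynomials in $x,y$. The Newton polygons of $G_{r+1}$ and $G_{r+2}$ are the triangles whose vertices are the exponents of
\begin{equation}\label{tri}
1,\ \ x,\ \ (t/\xi)^r\qquad\text{and}\qquad 1,\ \ y^{-1},\ \ (t/\xi)^{r+1}.
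\end{equation}
The recurrence also gives $G_{j+1}G_{j-1}-G_j^2=t\xi^{-j}$. Hence the functions $\tau_j=\xi^jG_j^2/t$ satisfy $\tau_{j+1}\tau_{j-1}=(1+\tau_j)^2$. Since $(P,Q)=(\tau_{r+2},\tau_{r+1})$, we get
$$
\bk(P,Q)=\bk(\tau_1,\tau_0)=\bk(\xi,t)=\bk(x,y).
$$

The relation between the $\tau_j$ also shows that $\Phi_r=\Phi_{r+1}\circ\theta$, where $\theta$ is the mutation of level $0$ with $(a,b)=(r+1,r)$, $\pi=1+t$ and $e=2$.
\end{example}

\begin{theorem}\label{sharp}
Let $r\ge3$, and let $A=\bk[P,Q]\preceq B=\bk[x,y]$ be given by $\Phi_r$. Every sequence of exchanges joining $A$ to $B$ through planes over $A$ contains a mutation with $b\ge r-1$.
\end{theorem}

\begin{proof}
Let $C$ be a prime divisor with $A\subseteq\OO_C$ and $B\not\subseteq\OO_C$, and put $v=v_C$. We first show that $v(t)=0$ or $v(t/\xi)=0$. Suppose not. The sides of the first triangle in \eqref{tri} are parallel to the exponents of $x$, $t$ and $t/\xi$. So if $v(x)\ne0$, a single monomial of $G_{r+1}$ has least value, and
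$$
0\le v(Q)\le v(y)+2\min(0,v(x)).
$$
In the same way, if $v(y)\ne0$, then
$$
0\le v(P)\le v(x)+2\min(0,v(y)).
$$
If $v(x)<0$, the first inequality gives $v(y)>0$, and the second then gives $v(x)\ge0$. The case $v(y)<0$ is symmetric. So $v(x),v(y)\ge0$, a contradiction.

Therefore $(v(x),v(y))$ is a nonzero integer multiple of $(r,-r-1)$ or of $(r-1,-r)$. The center of $C$ on $\PP^1\times\PP^1$ is thus $c=(0,\infty)$ or $c=(\infty,0)$, and
\begin{equation}\label{big}
v(\varphi)\ge r-1\quad\text{for all }\varphi\in\mm_c .
\end{equation}

Now take a sequence as in the statement. A mutation with exponent $e$ is a succession of $|e|$ mutations with the same $a,b,\pi$ and exponent $\pm1$. If the first and last planes contain $A$, so do the intermediate ones, by \ref{mut}(c) and \eqref{expand}. So we may assume that all exponents are $\pm1$.

Since $P$ is reducible, $A\ne B$. Going from $B$ towards $A$, we therefore meet a step from a plane $B_1\supseteq B$ to a plane $B_2\not\supseteq B$. Let $(x_1,y_1)$ be the coordinates of $B_1$ used in that step, and let $C$ be the new curve of $B_2$. Then $A\subseteq\OO_C$ and $B\not\subseteq\OO_C$, so the first part of the proof applies. For a line exchange, one of $x_1^{\pm1}$ has value $1$ along $C$. For a mutation with $b=0$, $\pi(x_1)$ has value $1$. For a mutation with $b\ge1$, one of $x_1^{\pm1}$ has value $b$. Let $\varphi\in\bk(x_1)$ be this function.

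The rational map $x_1:\PP^1\times\PP^1\dashrightarrow\PP^1$ is defined at $c$. Otherwise there would be a prime divisor $G$ with center $c$ whose valuation is trivial on $\bk(x_1)$. One of $x,y$ has a pole along $G$ and the other vanishes along it. Since $B\subseteq\bk(x_1)[y_1]$, the first fact forces $G$ to be the place $y_1=\infty$ of $K/\bk(x_1)$. But no nonzero element of $\bk(x_1)[y_1]$ vanishes at that place.

It follows that $\varphi\in\mm_c$, so $v(\varphi)\ge r-1\ge2$ by \eqref{big}. The step is therefore a mutation with $b\ge r-1$.
\end{proof}

\begin{remark}
The same proof shows that, for $r\ge3$, $\Phi_r$ cannot be reached from the identity through polynomial maps by means of automorphisms and maps
$$
(x,y)\mapsto\Big(\frac{\alpha x+\beta}{\gamma x+\lambda},\ g_1(x)y+g_2(x)\Big),\qquad g_1,g_2\in\bk(x).
$$
Indeed, along every curve put in by such a map, some element of $\bk(x)$ has value $1$. This is in contrast with the automorphisms of $\aff^2$, which by the Jung--van der Kulk theorem are products of affine and triangular maps.
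\end{remark}

\end{document}
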